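\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On Borg's theorem for spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borg's theorem says that a potential on the circle which splits none of the double eigenvalues is constant. We prove the same for the sphere of every dimension: if $V$ is real and bounded and $\Delta+V$ has the eigenvalue multiplicities of $\Delta$, then $V$ is constant. For smooth non-constant $V$ on $S^n$, $n\geq2$, we show that the $k$-th eigenvalue splits by at least $ck^{-2}$ for all large $k$. We also show that a smooth metric on $S^2$ with the multiplicities, area and diameter of the round metric is round.
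\end{abstract}

\maketitle

\section{Introduction}

One of the oldest results of inverse spectral theory is the theorem of Borg \cite{Bo} that a Hill operator with all gaps closed has constant potential. Its hypothesis concerns only the multiplicities of the eigenvalues, and not their values. Guillemin \cite{Gu1,Gu2} took up the corresponding question for Schr\"odinger operators on compact rank one symmetric spaces. By his work and that of Weinstein \cite{We}, a potential which splits no eigenvalue has the same mean over every closed geodesic. On the projective spaces this makes it constant, but on a sphere it says nothing about the odd part. Guillemin and Widom \cite{Wi} showed that a nonzero smooth odd potential moves the $k$-th eigenvalue by an amount of order $k^{-2}$. The mean displacement of that order vanishes on $S^2$, so there the eigenvalue must split. On $S^n$ with $n\geq3$ the mean displacement does not vanish, and the eigenvalue might move as a whole. To our knowledge the question has remained open in all these dimensions.

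In this note we settle it. We adapt an idea from the work of Galkowski--Wunsch \cite{GW} on cones that do not diffract. There a propagator is confined by hypothesis to a thin set, and hence is a finite sum of derivatives of delta functions. Its order determines which terms occur, and expanding in eigenfunctions then gives an exact identity at every eigenvalue. We have no hypothesis on supports. We show, however, that degeneracy and finite speed of propagation produce one: the wave kernel between antipodal points, after a suitable convolution in time, is supported at a single instant. This carries information from infinite frequency down to the ground state.

The same argument applies to a problem of Yau \cite{Ya}, which asks whether the multiplicities characterize the round metric on $S^2$. Here our result is only partial, since we need one pair of points to serve as antipodes.

To state the results, let $\Delta$ be the nonnegative Laplacian on the unit sphere $S^n$, $n\geq2$. It has eigenvalue $\kappa_k=k(k+n-1)$ on the space $\HH_k$ of spherical harmonics of degree $k$, whose dimension is $d_k\asymp k^{n-1}$. Let $H=\Delta+V$ with $V\in L^\infty(S^n;\RR)$.

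\begin{definition}
We call $H$ \emph{maximally degenerate} if its distinct eigenvalues $\lambda_0<\lambda_1<\cdots$ have multiplicities $d_0,d_1,\dots$.
\end{definition}

\begin{theorem}\label{t:borg}
Let $n\geq2$ and $V\in L^\infty(S^n;\RR)$. If $\Delta+V$ is maximally degenerate, then $V$ is constant almost everywhere.
\end{theorem}

For smooth potentials we can also say how far the eigenvalues split.

\begin{definition}
List the eigenvalues of $H$ in increasing order with multiplicity, and cut the list into consecutive blocks of lengths $d_0,d_1,\dots$. The block of length $d_k$ is the $k$-th \emph{band}. Its \emph{width} $w_k$ is the difference between its last and first members.
\end{definition}

By the min-max principle, the $k$-th band lies within $\|V\|_\infty$ of $\kappa_k$. We write $\avg$ for the mean value of a function.

\begin{theorem}\label{t:width}
Let $n\geq2$ and let $V\in C^\infty(S^n;\RR)$ be non-constant. Then $\liminf k^2w_k>0$. If $V$ is odd, then
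$$
\liminf_{k\to\infty}k^2w_k>\frac{n-2}{4}\avg_{S^n}V^2 .
$$
\end{theorem}

\begin{remark}
The power of $k$ is sharp, since $w_k=O(k^{-2})$ for odd $V$ \cite{Gu1}. The theorem shows that the finite-gap potentials of the circle have no smooth real analogue on any higher sphere. Its proof uses the second band invariant of Guillemin \cite{Gu3} and Uribe \cite{Ur}, which we derive again below. The point is to show that this invariant is never constant.
\end{remark}

Jakobson--Zelditch \cite{JZ} proved that every invariant probability measure on $S^*S^n$ is a quantum limit for $\Delta$, i.e., the microlocal defect measure of a sequence of normalized eigenfunctions. Maci\`a--Rivi\`ere \cite{MR} showed that a non-constant band invariant destroys this property. Their argument and Theorem~\ref{t:width} give the following converse.

\begin{corollary}\label{c:limits}
Let $n\geq2$ and $V\in C^\infty(S^n;\RR)$. If the uniform measure on every closed geodesic is a quantum limit for $\Delta+V$, then $V$ is constant.
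\end{corollary}

We turn to metrics. Engman \cite{En} answered Yau's question for surfaces of revolution, by means of a trace formula for each angular mode. Zelditch \cite{Ze} proved that any metric on $S^2$ with the round multiplicities is Zoll. We replace the circle action in Engman's theorem by a condition on the diameter.

\begin{theorem}\label{t:metric}
Let $g$ be a smooth metric of area $4\pi$ on $S^2$ whose Laplace eigenvalues have multiplicities $1,3,5,\dots$. If $\diam(S^2,g)\geq\pi$, then $g$ is round. The condition on the diameter is automatic if $g$ has an orientation-preserving isometry of order two.
\end{theorem}

We expect the condition on the diameter to be unnecessary, but we have not been able to remove it.

\section{Proof of Theorem~\ref{t:borg}}

Put $\rho=(n-1)/2$. We begin with a statement in one variable. Splitting a function at the origin and convolving, as we do below, is a classical device in the theory of mean periodic functions \cite{Ka}.

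\begin{lemma}\label{l:support}
Let $0<\lambda_0<\lambda_1<\cdots$ satisfy $\lambda_k=(k+\rho)^2+O(1)$, and put $P(\lambda)=\prod_{k\geq0}(1-\lambda/\lambda_k)$. Let $j\geq-1$ and $a_k=O(k^{n-1+j})$, and suppose that the distribution
$$
u(t)=\sum_{k\geq0}a_k\cos\big(t\sqrt{\lambda_k}\big)
$$
vanishes on $(-\pi,\pi)$. Then there is a polynomial $p$ of degree at most $j/2$ such that
$$
a_k=-\frac{p(\lambda_k)}{P'(\lambda_k)}\quad(k\geq0),\qquad
\int_0^\infty e^{izt}u(t)\,dt=-iz\,\frac{p(z^2)}{P(z^2)}\quad(\Im z>0).
$$
In particular, if $j=-1$ then every $a_k$ is zero.
\end{lemma}

\begin{proof}
We first estimate $P$, by comparison with
$$
P_0(z^2)=\prod_{k\geq0}\Big(1-\frac{z^2}{(k+\rho)^2}\Big)
=\frac{\Gamma(\rho)^2}{\pi}\,\frac{\Gamma(1-\rho+z)}{\Gamma(\rho+z)}\,\sin\pi(\rho-z).
$$
Let $z\to\infty$ in $\Re z\geq0$, outside the discs $|z-k-\rho|<1/4$. Then $\sum_k|(k+\rho)^2-z^2|^{-1}=O(|z|^{-1}\log|z|)$, so
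$$
\frac{P(z^2)}{P_0(z^2)}=\prod_k\frac{(k+\rho)^2}{\lambda_k}\;\prod_k\Big(1+\frac{\lambda_k-(k+\rho)^2}{(k+\rho)^2-z^2}\Big)
$$
has a nonzero limit. By Stirling's formula,
$$
|P(z^2)|\asymp|z|^{2-n}e^{\pi|\Im z|}
$$
for such $z$. The maximum principle extends the upper bound into the discs. Hence, by the Paley--Wiener--Schwartz theorem, $P(z^2)$ is the Fourier transform of a distribution $\psi$ supported in $[-\pi,\pi]$. Moreover, for large $k$ the function $P(z^2)/(z^2-\lambda_k)$ has no zero in the $k$-th disc and has size $\asymp k^{1-n}$ on its boundary. Therefore
\begin{equation}\label{e:Pprime}
|P'(\lambda_k)|\asymp k^{1-n}.
\end{equation}

Since $P(\lambda_k)=0$ for all $k$, we have $\psi*u=0$. Write $u=u_++u_-$, with $u_\pm$ supported in $\pm[\pi,\infty)$. Then
$$
\psi*u_+=-\psi*u_- .
$$
The left side is supported in $t\geq0$ and the right side in $t\leq0$. Thus $\psi*u_+$ is supported at the origin, and is a finite sum of derivatives of $\delta$. Writing $\hat u_+(z)=\int e^{izt}u_+(t)\,dt$, we conclude that
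\begin{equation}\label{e:poly}
P(z^2)\,\hat u_+(z)=r(z),\qquad \Im z>0,
\end{equation}
for some polynomial $r$.

For $N$ large, $v=\sum(-\lambda_k)^{-N}a_k\cos(t\sqrt{\lambda_k})$ converges absolutely, and $u_+$ differs from $\partial_t^{2N}(1_{t>0}\,v)$ by a distribution supported at the origin. So, up to a polynomial,
$$
\hat u_+(z)=\sum_k\frac{z^{2N}}{\lambda_k^N}\,\frac{iz\,a_k}{z^2-\lambda_k}.
$$
This is meromorphic in the plane, with residue $ia_k/2$ at $\pm\sqrt{\lambda_k}$. Now \eqref{e:poly} gives
$$
r\big(\pm\sqrt{\lambda_k}\big)=\pm i\sqrt{\lambda_k}\,P'(\lambda_k)\,a_k .
$$
Hence $r$ is odd, say $r(z)=-iz\,p(z^2)$, and $p(\lambda_k)=-P'(\lambda_k)a_k$. By \eqref{e:Pprime} this is $O(k^j)$, which bounds the degree of $p$.
\end{proof}

Let $\Pi_k^0$ be the orthogonal projection onto $\HH_k$. For large $k$ the bands are disjoint, and we let $\Pi_k$ be the spectral projection of $H$ for the $k$-th band. On the circle $|\lambda-\kappa_k|=k$ the resolvents of $\Delta$ and $H$ have norm $O(k^{-1})$. Integrating the resolvent identity around this circle gives
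\begin{equation}\label{e:proj}
\|\Pi_k-\Pi_k^0\|=O(k^{-1}).
\end{equation}
For an oriented great circle $\gamma(t)=x\cos t+v\sin t$, let $e_{k,\gamma}\in\HH_k$ be the $L^2$-normalized multiple of $y\mapsto(y\cdot(x+iv))^k$. Recall that the defect measure of this sequence is the uniform measure on the lift of $\gamma$ to $S^*S^n$.

For smooth potentials the next lemma is contained in \cite{Gu1,We}.

\begin{lemma}\label{l:even}
If $V\in L^\infty(S^n;\RR)$ and $\liminf w_k=0$, then the even part of $V$ is constant.
\end{lemma}

\begin{proof}
Let $\kappa_k+s_k$ belong to the $k$-th band, so that $\|(H-\kappa_k-s_k)\Pi_k\|\leq w_k$. Multiplying on the left by $\Pi_k^0$ and using \eqref{e:proj}, we get
$$
\|\Pi_k^0(V-s_k)\Pi_k^0\|\leq w_k+O(k^{-1}).
$$
Rotations commute with $\Pi^0_k$. So the same bound holds for the smooth function $V_\eta(x)=\int V(Rx)\eta(R)\,dR$, where $\eta$ is any smooth probability density on $SO(n+1)$. Test the bound on $e_{k,\gamma}$, and let $k\to\infty$ along a sequence on which $w_k\to0$. We find that the mean of $V_\eta$ over $\gamma$ is independent of $\gamma$. By Funk's theorem, an even function is determined by its means over great circles, so the even part of $V_\eta$ is constant. Now let $\eta$ concentrate at the identity.
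\end{proof}

Suppose now that $H$ is maximally degenerate. After adding a constant to $V$ we may assume $H>0$. Then $\lambda_k=(k+\rho)^2+O(1)$, and for every $k\geq0$ we may take $\Pi_k$ to be the projection onto the $\lambda_k$-eigenspace. Let $Z_k(x,y)$ be its kernel. By $L^p$ elliptic regularity some power of $H^{-1}$ maps $L^2$ to $C^0$, so $Z_k$ is continuous and is bounded by a power of $k$.

Fix $f\in C(S^n)$ of mean zero, let $\sigma$ denote pullback by the antipodal map, and put
$$
a_k=\int_{S^n}f(x)Z_k(x,-x)\,dx=\tr(f\,\Pi_k\,\sigma).
$$
The kernel of $\Pi_k^0$ is constant on antipodal pairs, so $\tr(f\,\Pi_k^0\,\sigma)=0$. Since $\Pi_k-\Pi_k^0$ has rank at most $2d_k$, \eqref{e:proj} gives
$$
a_k=O(k^{n-2}).
$$
Next, for $\chi\in C_c^\infty(-\pi,\pi)$ the operator $\int\chi(t)\cos(t\sqrt H)\,dt$ has the continuous kernel
$$
\sum_kZ_k(x,y)\int\chi(t)\cos\big(t\sqrt{\lambda_k}\big)\,dt,
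$$
where the series converges uniformly. By finite speed of propagation, which holds for bounded potentials, this kernel vanishes at $y=-x$. Thus $\sum a_k\cos(t\sqrt{\lambda_k})$ vanishes on $(-\pi,\pi)$. Lemma~\ref{l:support} with $j=-1$ now gives $a_0=0$.

We have $Z_0(x,y)=\phi(x)\phi(y)$, where the ground state $\phi$ is strictly positive and belongs to $W^{2,p}$ for every $p<\infty$. Since $f$ was an arbitrary function of mean zero, we have proved that
$$
\phi(x)\,\phi(-x)\quad\text{is constant.}
$$
In other words, $h=\log\phi$ is the sum of a constant and an odd function. The eigenvalue equation reads
$$
V-\lambda_0=-\Delta h+|\nabla h|^2 .
$$
On the right, the first term is odd and the second is even. By Lemma~\ref{l:even}, the continuous function $|\nabla h|^2$ is therefore constant. It vanishes at a maximum of $h$. Hence $h$ is constant and $V=\lambda_0$. \qed

\section{Proof of Theorem~\ref{t:width}}

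If the even part of $V$ is not constant, then $\liminf w_k>0$ by Lemma~\ref{l:even}. We may therefore assume that $V$ is odd and nonzero. Multiplication by $V$ then exchanges even and odd functions.

Put
$$
R_k=(\Delta-\kappa_k)^{-1}(1-\Pi_k^0),\qquad B_k=-\Pi_k^0VR_kV\big|_{\HH_k},
$$
and note that $\|R_k\|=O(k^{-1})$. We first identify $B_k$ to leading order.

Let $A=\sqrt{\Delta+\rho^2}$, which equals $a=k+\rho$ on $\HH_k$. By Egorov's theorem, $V(t)=e^{itA}Ve^{-itA}$ is a smooth $2\pi$-periodic family in $\Psi^0$. Its principal symbol is $V\circ\Phi_t$, where $\Phi_t$ is the homogeneous geodesic flow. Write $V(t)=\sum e^{imt}V_m$. Then $V_m$ maps $\HH_k$ to $\HH_{k+m}$, only odd $m$ occur, and $\|V_m\|$ decays rapidly in $m$. We have
$$
B_k=-\sum_{m\geq-k}\frac{V_{-m}V_m}{m(2a+m)},\qquad
\frac{1}{m(2a+m)}=\frac1{2am}-\frac1{4a^2}+\frac{m}{4a^2(2a+m)} .
$$
Here $2a+m\geq a$, while $V_m$ vanishes on $\HH_k$ for $m<-k$. Therefore, in operator norm,
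\begin{equation}\label{e:BQ}
4a^2B_k=Q|_{\HH_k}+O(k^{-1}),
\end{equation}
where
\begin{align*}
Q&=\sum_mV_{-m}V_m+A\sum_m\frac1m[V_m,V_{-m}]\\
&=\frac1{2\pi}\int_0^{2\pi}V(t)^2\,dt+\frac{A}{2\pi i}\int_0^{2\pi}\!\!\int_0^t[V(t),V(s)]\,ds\,dt .
\end{align*}
The operator $Q$ lies in $\Psi^0$ and commutes with $\Delta$. Its principal symbol $q$ is thus a function on the space of oriented great circles.

\begin{lemma}\label{l:osc}
$\liminf 4k^2w_k\geq\max q-\min q$.
\end{lemma}

\begin{proof}
Let $B_ke=be$ with $\|e\|=1$. By \eqref{e:BQ}, $b=O(k^{-2})$. Put $\tilde e=\sum_{j=0}^3(-R_kV)^je$, so that $\tilde e=e+O(k^{-1})$. Then
$$
(H-\kappa_k)\tilde e=\Pi_k^0V\sum_{j=0}^2(-R_kV)^je+V(-R_kV)^3e .
$$
The terms $j=0$ and $j=2$ vanish by parity, and the term $j=1$ is $be$. Hence $(H-\kappa_k-b)\tilde e=O(k^{-3})$, and $\kappa_k+b$ lies within $O(k^{-3})$ of the $k$-th band. So the spectrum of the self-adjoint operator $B_k$ has diameter at most $w_k+O(k^{-3})$. On the other hand, $4a^2\langle B_ke_{k,\gamma},e_{k,\gamma}\rangle\to q(\gamma)$ for every $\gamma$.
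\end{proof}

We now compute $q$. For $\gamma(t)=x\cos t+v\sin t$, let $F(t)\in\RR^{n+1}$ be the component of $\nabla V(\gamma(t))$ orthogonal to $x$ and $v$. With $x$ fixed and $\nabla_v$ denoting the gradient on the unit sphere of $T_xS^n$, we have
\begin{equation}\label{e:grad}
\nabla_v\,V(\gamma(t))=\sin t\,F(t).
\end{equation}
It follows that $\{V\circ\Phi_t,V\circ\Phi_s\}=|\xi|^{-1}\sin(t-s)\,F(t)\cdot F(s)$. The symbol of a commutator is $1/i$ times the Poisson bracket, so
\begin{equation}\label{e:q}
q(\gamma)=\avg_\gamma V^2-\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^t\sin(t-s)\,F(t)\cdot F(s)\,ds\,dt .
\end{equation}

\begin{lemma}\label{l:mean}
The mean of $q$ over $S^*S^n$ is $-(n-2)\avg_{S^n}V^2$.
\end{lemma}

\begin{proof}
Let $C(t)$ and $D(t)$ be the means over $S^*S^n$ of $V(\gamma(0))V(\gamma(t))$ and of $F(0)\cdot F(t)$. The linear function $\ell(v)=v\cdot\nabla V(x)$ has $\nabla_v\ell=F(0)$, and it is an eigenfunction on the unit sphere of $T_xS^n$ with eigenvalue $n-1$. We integrate by parts in $v$ using \eqref{e:grad}, and then use the invariance of Liouville measure, to obtain
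$$
\sin t\,D(t)=(n-1)\avg_{S^*S^n}\big[\ell(v)\,V(\gamma(t))\big]=-(n-1)\,C'(t).
$$
Since $V$ is odd, $\int_0^{2\pi}C=0$. By \eqref{e:q}, the mean of $q$ is therefore
$$
C(0)+\frac{n-1}{2\pi}\int_0^{2\pi}(2\pi-t)\,C'(t)\,dt=C(0)-(n-1)C(0).
$$
As $C(0)=\avg_{S^n}V^2$, this proves the lemma.
\end{proof}

\begin{lemma}\label{l:positive}
Through every point of $S^n$ there is a great circle $\gamma$ with $q(\gamma)\geq\avg_\gamma V^2$.
\end{lemma}

\begin{proof}
The gradient of an odd function is even, so $F(t)=\sum F_me^{imt}$ with only even $m$ occurring. The function $y(t)=\int_0^t\sin(t-s)F(s)\,ds$ solves $y''+y=F$. It thus differs from $\sum(1-m^2)^{-1}F_me^{imt}$ by a combination of $e^{\pm it}$, which is orthogonal to $F$. So \eqref{e:q} becomes
$$
q(\gamma)=\avg_\gamma V^2-|F_0|^2+\sum_{m\neq0,\ m\text{ even}}\frac{|F_m|^2}{m^2-1}.
$$
It suffices to find a great circle through the given point $x$ with $F_0=0$.

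Regard $F_0$ as a function of $v$ on the unit sphere $S^{n-1}\subset T_xS^n$. It takes values in $T_xS^n$, and satisfies $F_0(v)\perp v$ and $F_0(-v)=F_0(v)$. Suppose it had no zero. Then $F_0/|F_0|$ would be an even map from $S^{n-1}$ to itself, and so would have even degree. Being everywhere orthogonal to $v$, it would also be homotopic to the identity. This is a contradiction.
\end{proof}

Applying Lemma~\ref{l:positive} at a point where $V\neq0$ gives $\max q>0$. Lemma~\ref{l:mean} gives $\min q\leq-(n-2)\avg_{S^n}V^2$. The theorem now follows from Lemma~\ref{l:osc}. \qed

\begin{proof}[Proof of Corollary~\ref{c:limits}]
We use the normal form given by the averaging method \cite{We,Gu3}. There are a unitary $U\in\Psi^0$ with principal symbol $1$ and a classical self-adjoint $W\in\Psi^0$ commuting with $\Delta$ such that $U^*HU-\Delta-W$ is smoothing. Let $\phi$ be a normalized eigenfunction of $H$ whose eigenvalue $\lambda$ lies in the $k$-th band, and put $e=\Pi_k^0U^*\phi$. Then
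\begin{equation}\label{e:quasi}
\|e-\phi\|=o(1),\qquad(\kappa_k+W-\lambda)e=O(k^{-\infty}).
\end{equation}

Suppose that $V$ is not constant. Subtract real multiples of $1,A^{-1},A^{-2}$ from $W$ in turn, for as long as the leading symbol is constant on $S^*S^n$. We cannot reach $\Psi^{-3}$, since \eqref{e:quasi} would then give $w_k=O(k^{-3})$, contrary to Theorem~\ref{t:width}. So $W=c(A)+A^{-j}W'$, where $c$ is a real function, $j\leq2$, and $W'\in\Psi^0$ is self-adjoint, commutes with $\Delta$, and has non-constant principal symbol $w'$.

By \eqref{e:quasi}, $e$ is an eigenfunction of $W'$ up to $O(k^{-\infty})$. Hence $\langle[W',B]e,e\rangle\to0$ for every $B\in\Psi^1$, and each quantum limit $\mu$ satisfies $\int\{w',b\}\,d\mu=0$, where $b$ is the symbol of $B$. Take $b=|\xi|\,\tilde b$ with $\tilde b$ an arbitrary smooth function on the symplectic manifold of oriented great circles. If $\mu$ is the uniform measure on $\gamma$, we obtain $\{w',\tilde b\}(\gamma)=0$, so $\gamma$ is a critical point of $w'$. This cannot hold for every $\gamma$.
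\end{proof}

\section{Proof of Theorem~\ref{t:metric}}

In this section $\Delta$ is the Laplacian of $g$, its distinct eigenvalues are $0=\lambda_0<\lambda_1<\cdots$, and $Z_k$ is the kernel of the projection onto the $\lambda_k$-eigenspace. By \cite{Ze}, all geodesics of $g$ are closed. They have the same minimal period \cite{GG}, which is $2\pi$ because the area is $4\pi$ \cite[Chapter 2]{Be}. On such a sphere the large eigenvalues form clusters, the $j$-th of which consists of $2j+1$ eigenvalues within $O(1)$ of $j(j+1)$ \cite{We,Co}. Since $\lambda_k\sim k^2$ by Weyl's law and $\lambda_k$ has multiplicity $2k+1$, it fills the $k$-th cluster when $k$ is large. Thus
$$
\lambda_k=\big(k+\tfrac12\big)^2+O(1).
$$

We first prove the last sentence of the theorem. An orientation-preserving isometry of order two has two fixed points, at each of which its differential is $-I$. A minimizing geodesic between them and its image join smoothly into a closed geodesic. This has length at least $2\pi$, so the two points are at distance at least $\pi$.

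Now fix $x,y$ at distance at least $\pi$. Let $G_\lambda$ be the kernel of $(\Delta-\lambda)^{-1}$, which off the diagonal is smooth and depends meromorphically on $\lambda$. Put $E(\lambda)=\prod_{k\geq1}(1-\lambda/\lambda_k)$.

\begin{lemma}\label{l:jets}
If $L$ is a differential operator of order $j$ near $(x,y)\in S^2\times S^2$, then $\lambda E(\lambda)\,(LG_\lambda)(x,y)$ is a polynomial in $\lambda$ of degree at most $j/2$.
\end{lemma}

\begin{proof}
Put $H=\Delta+1$ and $a_k=(LZ_k)(x,y)$. H\"ormander's bound on the spectral function \cite{Ho}, together with elliptic estimates for derivatives, gives $a_k=O(k^{1+j})$. By finite speed of propagation, $u(t)=\sum a_k\cos(t\sqrt{\lambda_k+1})$ vanishes on $(-\pi,\pi)$. Moreover,
$$
\int_0^\infty e^{izt}\cos\big(t\sqrt H\big)\,dt=-iz\,(H-z^2)^{-1},\qquad\Im z>0 .
$$
Near $(x,y)$ the kernel of the left side is unchanged if we cut off smoothly to $t\geq1$. The eigenfunction expansion then converges in $C^\infty$, and so $\int_0^\infty e^{izt}u\,dt=-iz\,(LG_{z^2-1})(x,y)$. Now apply Lemma~\ref{l:support} to the sequence $\lambda_k+1$, for which $P(\lambda+1)$ is a nonzero constant multiple of $\lambda E(\lambda)$.
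\end{proof}

We determine these polynomials from their behavior at $\lambda=0$, where conformal invariance is available. We have
$$
G_\lambda=-\frac1{4\pi\lambda}+\GG+\lambda\,\GG_2+O(\lambda^2),
$$
where $\GG$ is the Green function of mean zero and $\GG_2=\GG\circ\GG$. Choose a conformal coordinate $\zeta$ on $S^2$ with $\zeta(x)=0$ and $\zeta(y)=\infty$. Use $z=\zeta$ on the first factor and $w=1/\zeta$ on the second. Then
\begin{equation}\label{e:green}
4\pi\,\GG(z,w)=-\log|1-zw|^2+a(z)+b(w)
\end{equation}
with $a,b$ smooth on $\mathbb C$.

Let $L_0=1$, $L_1=\partial$, $L_{\bar1}=\bar\partial$ and $L_2=\partial^2$, and consider the $4\times4$ matrix
$$
m_{ij}(\lambda)=4\pi E(\lambda)\,\big(L_i^zL_j^wG_\lambda\big)(0,0).
$$
By Lemma~\ref{l:jets}, $m_{00}=-1/\lambda$. The other entries are regular at $\lambda=0$. So the lemma shows that those of total order $1$ vanish, those of total order $2$ or $3$ are constant, and $m_{22}$ is a polynomial of degree at most one. Evaluating at $\lambda=0$ by means of \eqref{e:green}, we find that $\partial a(0)=\partial b(0)=0$ and
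$$
m(\lambda)=\begin{pmatrix}-1/\lambda&0&0&\beta\\0&1&0&0\\0&0&1&0\\ \alpha&0&0&m_{22}(\lambda)\end{pmatrix},
\qquad m_{22}(0)=2,
$$
where $\alpha=\partial^2a(0)$ and $\beta=\partial^2b(0)$.

To find the slope of $m_{22}$, define distributions on $S^2$ by
$$
X_j=4\pi\,\partial_z^j\GG(0,\cdot),\qquad Y_j=4\pi\,\partial_w^j\GG(\cdot,0),\qquad j=1,2 .
$$
They have mean zero, and $X_j$ is singular only at $x$ while $Y_j$ is singular only at $y$. Hence
$$
m_{jj}'(0)=\avg(X_jY_j)+E'(0)\,m_{jj}(0).
$$
By \eqref{e:green},
$$
X_1=\zeta^{-1},\qquad Y_1=\zeta,\qquad X_2=\zeta^{-2}+\alpha,\qquad Y_2=\zeta^2+\beta,
$$
with principal values at the double poles. Thus $X_1Y_1=1$ and $(X_2-\alpha)(Y_2-\beta)=1$ as distributions on $S^2$. The second identity gives $\avg(X_2Y_2)=1-\alpha\beta$. Since $m_{11}$ is constant, the first gives $E'(0)=-1$. Therefore $m_{22}(\lambda)=2-(1+\alpha\beta)\lambda$, and
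$$
\det m(\lambda)=-\frac{m_{22}(\lambda)}{\lambda}-\alpha\beta=\frac{\lambda-2}{\lambda}.
$$

On the other hand, $E(\lambda)G_\lambda$ equals $-E'(\lambda_1)Z_1$ at $\lambda=\lambda_1$, and $Z_1$ has rank three. So $\det m(\lambda_1)=0$, and $\lambda_1=2$. Hersch's theorem \cite{He} states that a metric of area $4\pi$ on $S^2$ has $\lambda_1\leq2$, with equality only if it is round. \qed

\end{document}
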